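\documentclass[11pt,a4paper,reqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\E{\mathrm E}
\renewcommand\P{\mathrm P}
\newcommand\bE{\mathbb E}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cC{\mathcal C}
\newcommand\cH{\mathcal H}
\newcommand\dd{\mathrm d}

\begin{document}

\title{Superdiffusivity of the random walk on the\\ planar symmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a random walk on $\ZZ^2$ that is pushed to the right by the particles, and to the left by the holes, of a symmetric exclusion process with rate $\nu$ and density $1/2$. When the push is weak or the environment is fast, we prove that the walk is superdiffusive. Its variance is $(2\nu+o(1))\,t\log\log t$, with a constant that does not depend on the strength of the push, and it satisfies an almost sure quenched invariance principle on that scale. Its mobility vanishes at an explicit rate. The proof is a renormalization scheme for marginal disorder that requires no invariant measure for the environment seen from the walker.
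\end{abstract}

\section{Introduction}\label{s:intro}

A random walk in a dynamic random environment is expected to be diffusive when the environment forgets its past quickly enough. Limit theorems have been obtained under weaker and weaker mixing assumptions, by means of regeneration times \cite{SZe,CZ} and of renormalization \cite{BHT}. Combining the two, Allasia, Baldasso, Blondel and Teixeira \cite{ABBT} proved a central limit theorem for environments with a random Markov property and polynomial decoupling. The question behind this line of work is where diffusive behavior ends. Can a slowly mixing particle system change the order of the fluctuations of the walk?

The test cases are the symmetric exclusion process and the Poisson system of independent walks. In dimension one, the walk is diffusive when its speed is not zero \cite{HS,HKT}, which is the case for all densities but at most one \cite{CKR}; see \cite{CP} for environments with a drift. On the Poisson system, an invariance principle holds at every density in dimensions $d\ge 9$ \cite{BV}. In these regimes the walker escapes from the particles it has met. It cannot do so at zero speed in low dimension, and anomalous fluctuations have been suggested there on the basis of simulations and heuristics \cite{AT,Hu}. Even the sign of the anomaly is debated, see \cite[Section 1.2]{CKR}. To our knowledge, anomalous fluctuations have not been proved in any dimension for a walk with fixed parameters on one of these systems.

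In the present paper we prove that they occur in dimension two, and we compute them. This is the critical dimension. In time $t$, the walker explores a region of area $t$, whose density fluctuates by $t^{-1/2}$ and takes a time of order $t$ to relax. The displacement that results is comparable to the diffusive one, so that all scales matter. We show that each scale makes the walker slightly more diffusive and slightly less sensitive to the environment. The balance between the two effects produces a diffusivity of order $\log\log t$.

The paper is organised as follows. The rest of this section defines the model and states Theorem~\ref{t:main}. Section~\ref{s:construction} contains the construction of the environment and its relaxation properties. In Section~\ref{s:linear} we study how a small random perturbation of the heat kernel evolves to first order. Section~\ref{s:renorm} carries out the renormalization and ends with the proof of the theorem. Open problems are listed in Section~\ref{s:open}.

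\subsection{Notation}

We fix $\nu_0>0$. The letters $c,C$ denote positive constants that depend only on $\nu_0$ and may change from line to line; the same goes for the constants in $O(\cdot)$. We write $x=(x_1,x_2)$ for points of $\ZZ^2$ and $e_1,e_2$ for the canonical basis. A kernel $A$ acts by $Af(x)=\sum_yA(x,y)f(y)$.

\subsection{Random walk on the exclusion process}

The environment is the process $\sigma_t(x)\in\{-1,1\}$, $x\in\ZZ^2$, $t\in\RR$, in which the spins at the two ends of each edge are exchanged at rate $\nu$. The value $1$ stands for a particle. We denote by $\P_h$ its stationary law with i.i.d.\ spins of mean $h$, and we set $\P=\P_0$, which corresponds to density $1/2$.

Fix $\lambda\in(0,1]$. Given $\sigma$, the walk $X_t=(X^1_t,X^2_t)$ starts from $0$ and jumps
\begin{equation}
x\to x\pm e_1\ \text{ at rate }1\pm\lambda\sigma_t(x),\qquad x\to x\pm e_2\ \text{ at rate }1 .
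\end{equation}
Its law given $\sigma$ is the quenched law. The annealed expectation is denoted by $\bE_h$, and $\bE=\bE_0$.

\subsection{Diffusivity and mobility}

The \emph{diffusivity}, the \emph{mobility} and the \emph{effective disorder} at time $t$ are
\begin{equation}
D_t=\frac{\bE[(X^1_t)^2]}{2t},\qquad \mu_t=\frac1t\,\frac{\dd}{\dd h}\bE_h[X^1_t]\Big|_{h=0},\qquad \gamma_t=\frac{\mu_t}{\sqrt{\nu D_t}} .
\end{equation}
Note that $\bE[X_t]=0$ by symmetry. The number $\gamma_t$ compares the displacement caused by a typical density fluctuation with the spread of the walk.

\subsection{Main results}

\begin{theorem}\label{t:main}
For every $\nu_0>0$ there exists $\kappa_0>0$ such that the following holds whenever $\nu\ge\nu_0$ and $0<\lambda\le\min(1,\kappa_0\sqrt\nu)$.
\begin{enumerate}
\item Superdiffusivity. There exists $K=K(\lambda,\nu)\in\RR$ such that, as $t\to\infty$,
\[
D_t=\nu\log\log t-\tfrac32\,\nu\log\log\log t+K+o(1).
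\]
\item Quenched invariance principle. For $\P$-almost every $\sigma$, the quenched law of
\[
\bigg(\frac{X^1_{ut}}{\sqrt{2\nu\,t\log\log t}},\ \frac{X^2_{ut}}{\sqrt{2t}}\bigg)_{u\ge0}
\]
converges in the Skorokhod topology, as $t\to\infty$, to that of a standard planar Brownian motion.
\item Vanishing mobility. As $t\to\infty$,
\[
\mu_t^2\sim 4\pi\sqrt{1+\nu}\ \frac{(\nu\log\log t)^{3/2}}{\log t}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem covers every $\nu$ if $\lambda$ is small, and every $\lambda$ if $\nu$ is large. This includes the non-elliptic case $\lambda=1$. The leading terms do not depend on $\lambda$, although $D_t=1$ when $\lambda=0$. The result remains perturbative in $\lambda/\sqrt\nu$, and it uses the particle-hole symmetry to keep the speed equal to zero.
\end{remark}

The proof shows that the quenched transition kernel at time $t$ is within roughly $\gamma_t$ of a heat kernel, and that
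\begin{equation}\label{e:beta}
D_{2t}-D_t\approx2\nu\beta_t\mu_t^2,\qquad \mu_{2t}-\mu_t\approx-\beta_t\mu_t^3,\qquad\text{where }\ \beta_t=\frac{\log2}{8\pi(D_t+\nu)^{3/2}(1+\nu)^{1/2}}.
\end{equation}
Thus $D_t+2\nu\log\mu_t$ is nearly conserved while $\mu_t^{-2}$ grows roughly like $\log t$. The difficulty is that the disorder does not contract from one scale to the next. We isolate the three coefficients of a perturbation that do not contract, and prove that the rest of it does. Two of these coefficients are $D_t$ and $\mu_t$, and the third is trivial.

\paragraph{Relations to previous work}

At zero speed, Jara and Menezes \cite{JM} obtained a scaling limit for a one-dimensional walk whose rates are rescaled with the system. Huveneers and Simenhaus \cite{HS2} studied a particle in a potential that follows the deterministic heat equation. Polynomial lower bounds on the fluctuations of symmetric walks in other environments are given in \cite{BHKT}.

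Logarithmic superdiffusivity is known for diffusions in divergence-free planar drifts \cite{TV,CHT,ABK} and for the asymmetric exclusion process \cite{Yau,Mou}. Those models have an explicit invariant measure, on which the proofs rely. Here the product measure is not invariant for the environment seen from the walker. The walker correlates with its surroundings, which is why its mobility decays and the correction is doubly logarithmic.

Our scheme descends from the work of Bricmont and Kupiainen \cite{BK} on static environments in $d\ge3$, where the disorder decays as a power of the scale. We take from Sznitman and Zeitouni \cite{SZ} the use of H\"older norms for transition operators, and from Bolthausen and Zeitouni \cite{BZ} the replacement of the kernel at bad points. A logarithmic decay of the disorder in the static planar model was predicted in \cite{DL,Fi} by one-loop computations, of which \eqref{e:beta} is an analogue. Lemmas~\ref{l:relax} and~\ref{l:BG} are versions, uniform in the size of the support, of the relaxation estimates of \cite{JLQY} and of the Boltzmann--Gibbs principle.

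\section{Formal construction}\label{s:construction}

Attach to the edges independent Poisson clocks of rate $\nu$, and call $\omega$ this collection. A \emph{strand} is a path, indexed by $\RR$, that crosses an adjacent edge each time its clock rings. The strands partition $\ZZ^2\times\RR$. Each of them is a simple random walk, whose kernel $p_t$ satisfies
\begin{equation}\label{e:p}
\|p_t\|_\infty+\|p_t\|_{\ell^2}^2\le\frac C{1+\nu t},\qquad\|p_t(\cdot-z)-p_t\|_{\ell^2}\le\frac{C\|z\|_\infty}{\nu t}.
\end{equation}
We obtain $\P_h$ by giving the strands independent spins of mean $h$. This construction is invariant under time reversal. The model has two further \emph{symmetries}. The reflection $x_2\mapsto-x_2$ preserves every $\P_h$. The reflection $x_1\mapsto-x_1$ combined with $\sigma\mapsto-\sigma$ preserves $\P$.

Let $f$ be a bounded function of the spins in a bounded space-time region. The number of strands that meet the region is integrable, so we may differentiate conditionally on $\omega$ to compute the \emph{response}
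\begin{equation}
\cR f:=\frac{\dd}{\dd h}\E_h[f]\Big|_{h=0}=\sum_z\E[f\sigma_0(z)].
\end{equation}
It is invariant under space-time shifts of $f$. Since $X$ jumps at total rate $4$, its displacement has Poisson tails. Hence $\mu_t$ exists, and it is the limit of the same quantity for the walk stopped outside a large box.

We use two classical facts. The first is Liggett's inequality \cite[Proposition VIII.1.7]{Li}: if $Z^z$ is the strand through $(z,0)$, then for finite $U\subset\ZZ^2$ and bounded $g\ge0$,
\begin{equation}\label{e:liggett}
\E\Big[\prod_{z\in U}g(Z^z_t)\Big]\le\prod_{z\in U}p_t*g(z).
\end{equation}
The second is hypercontractivity \cite[Chapter 9]{OD}: if $F$ is a function of i.i.d.\ uniform signs and $F^{[k]}$ is its Fourier--Walsh component of degree $k$, then for $q\ge2$,
\begin{equation}\label{e:hyper}
\|F^{[k]}\|_q\le q^{k/2}\|F^{[k]}\|_2,\qquad\sum_k3^{-k}\|F^{[k]}\|_2^2\le\|F\|_{4/3}^2 .
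\end{equation}

\begin{lemma}\label{l:relax}
Let $r\ge1+\sqrt{\nu s}$, and let $f$ be a function of the spins in $[-r,r]^2\times[0,s]$ with $|f|\le1$.
\begin{enumerate}
\item[(a)] We have $|\cR f|\le Cr\|f\|_2$.
\item[(b)] If $\E[f]=0$, $q\ge2$ and $u>0$, then $\displaystyle\big\|\E[f|\sigma_{-u}]\big\|_q\le Cq\Big(\frac{r^2}{\nu u}+\frac{|\cR f|}{\sqrt{\nu u}}\Big)$.
\item[(c)] If $f\ge0$ depends only on $n$ spins of $\sigma_0$ and $\nu u\ge Cn$, then $\|\E[f|\sigma_{-u}]\|_2^2\le\E[f]^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha(z)$ be the probability that $Z^z$ meets the region on which $f$ depends. Then $\alpha(z)\le Ce^{-c\|z\|_\infty/r}$. The probability that all the strands through $U\times\{-u\}$ meet the region is at most $\prod_{z\in U}p_u*\alpha(z)$. To see this, test for meetings at finitely many times, apply \eqref{e:liggett} backwards between consecutive times to the strands that have not yet met the region, and let the mesh tend to zero.

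Put $\hat f_\omega(U)=\E[f\prod_{z\in U}\sigma_{-u}(z)\,|\,\omega]$. It vanishes unless all these strands meet the region, and $\sum_U\hat f_\omega(U)^2=\E[f^2|\omega]$. The Fourier--Walsh coefficients of $F=\E[f|\sigma_{-u}]$ are $\hat F(U)=\E[\hat f_\omega(U)]$. By Cauchy--Schwarz,
\begin{equation}\label{e:walsh}
\hat F(U)^2\le\E[\hat f_\omega(U)^2]\prod_{z\in U}p_u*\alpha(z).
\end{equation}
Take first $u=0$ and let $a(z)=\E[f\sigma_0(z)]$. Then $\sum_za(z)^2/\alpha(z)\le\|f\|_2^2$. Therefore $\sum|a(z)|\le Cr\|f\|_2$, which proves (a), and $\sum|a(z)|\,\|z\|_\infty\le Cr^2$.

Next let $\bar\alpha=\|p_u*\alpha\|_\infty\le Cr^2/(\nu u)$. Part (b) is trivial unless $q\bar\alpha\le1/4$. In that case \eqref{e:walsh} and \eqref{e:hyper} give $\sum_{k\ge2}\|F^{[k]}\|_q\le2q\bar\alpha$. The coefficients of $F^{[1]}$ are $p_u*a$, and $\|p_u*a-(\cR f)p_u\|_{\ell^2}\le Cr^2/(\nu u)$ by \eqref{e:p}. This proves (b).

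In (c), the region consists of $n$ points, so $\bar\alpha\le1/3$. The clocks only permute the variables of $f$. Hence \eqref{e:walsh} gives $\|F^{[k]}\|_2^2\le3^{-k}\|f^{[k]}\|_2^2$, and we conclude with \eqref{e:hyper}.
\end{proof}

\section{Linear evolution}\label{s:linear}

\subsection{Scales and norms}

In this section $T\ge1$ is a power of $2$, and $\gamma,D$ are numbers such that, with $L=\log(1/\gamma)$,
\begin{equation}\label{e:standing}
0<\gamma\le\gamma_0,\qquad\tfrac12\le D\le\nu L^2,\qquad\nu\le\gamma^{-3},\qquad\log T\le\gamma^{-3}.
\end{equation}
Here $\gamma_0$ is a small constant. Nothing changes below if the bounds on $D$ are relaxed by a factor $2$. Let $M$ be the power of $2$ in $[\gamma^{-100},2\gamma^{-100})$, and set
\[
w=\gamma^{-5},\qquad\ell=\gamma^2\sqrt T,\qquad\Lambda=\gamma^{-500}\sqrt T .
\]
A \emph{grid time} is a multiple of $T$ in $[0,M^4T]$, and a \emph{slab} is the interval between two consecutive grid times. A \emph{scale} is a power of $2$ in $[T,M^4T]$. There are at most $CL$ scales.

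We write $a\lesssim b$ for $a\le L^Cb$. A quantity is \emph{negligible} if it is at most $e^{-cL^3}$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. Both notions are stable under the loss of a factor $\gamma^{-C}$.

We use the coordinates $\pi_1(x)=x_1/\sqrt D$ and $\pi_2(x)=x_2$, the norm $|x|=\max_k|\pi_k(x)|$, and its balls $B(x,r)$. A \emph{large ball} is a ball $B(0,\gamma^{-C}\sqrt T)$, where $C$ is as large as needed. We denote by $\nabla$ the forward difference quotients and by $\partial_1,\partial_2$ the centered ones, both taken in the coordinates $\pi$.

Let $H_u=H^D_u$ be the semigroup of the walk that jumps by $\pm e_1$ at rate $D$ and by $\pm e_2$ at rate $1$. For $u\ge1/2$ and $0\le k\le3$, it satisfies the standard bound
\begin{equation}\label{e:heat}
|\nabla^kH_u(x,y)|\le CD^{-1/2}u^{-1-k/2}e^{-|x-y|/\sqrt u}.
\end{equation}
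Define a metric by $d(x,y)=(|x-y|\vee\ell)^{1/2}$ for $x\ne y$, and let $[f]$ be the Lipschitz constant of $f$ for $d$. Thanks to the floor $\ell$, errors that are uniformly very small will also be small for $[\,\cdot\,]$. For $u\ge T/2$ and $1\le k\le3$,
\begin{equation}\label{e:smooth}
\|\nabla^kH_uf\|_\infty\le Cu^{1/4-k/2}[f],\qquad[H_uf]\le\min\big([f],\,Cu^{-1/4}\|f\|_\infty\big).
\end{equation}
The local norm of a kernel $A$ with $A1=0$ is
\begin{equation}
\|A\|_s(x)=\sup_{[f]\le1}\ \max\bigg\{\frac{|Af(x)|}{s^{1/4}},\ \max_{0<|y-x|\le\sqrt s}\frac{|Af(x)-Af(y)|}{d(x,y)}\bigg\}.
\end{equation}
If $\|A\|_s\le\varepsilon$ on a set, then $[Af]\le2\varepsilon[f]$ on that set. Differentiating in $D$ and using \eqref{e:smooth}, we get, for $s\ge T$ and $\tilde D/D\in[\frac12,2]$,
\begin{equation}\label{e:changeD}
\|H^{\tilde D}_s-H^D_s\|_s\le C|\tilde D/D-1|.
\end{equation}

\begin{definition}\label{d:prec}
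Let $s>0$ be a grid time. An \emph{operator at time $s$} is a random kernel $A$ which is a function of $(\sigma_u)_{0\le u\le s}$, is covariant under spatial translations and the two symmetries, and satisfies
\begin{equation}\label{e:crude}
A1=0,\qquad\sum_y|A(x,y)|\,e^{|x-y|/\Lambda}\le\gamma^{-C}.
\end{equation}
It is \emph{local} if $A(0,\cdot)$ is supported in $B(0,L^C\sqrt s)$ and depends only on the spins at sites with $\|x\|_\infty\le L^C\sqrt{\nu s}$. For $\varepsilon\ge\gamma^C$, we write $A\prec_s\varepsilon$ if there is a local operator $A^\flat$ such that, w.o.p., for all $x\in B(0,\sqrt s)$,
\[
\sum_y|A(x,y)-A^\flat(x,y)|\ \text{ is negligible}\qquad\text{and}\qquad\|A\|_s(x)\lesssim\varepsilon .
\]
\end{definition}

By a union bound, such estimates hold w.o.p.\ on a large ball and for all shifts by grid times. This is all that we need in order to compose operators. Indeed, a Lipschitz function on a subset extends to $\ZZ^2$ with the same constant, and by \eqref{e:crude} the sites at distance more than $L^4\Lambda$ contribute negligibly. We use this remark without further mention. We denote by $A^{(j)}$ the shift of $A$ by the time $js$, and we write $A'=A^{(1)}$. We obtain the product rule
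\begin{equation}\label{e:product}
A\prec_s\varepsilon,\quad\tilde A\prec_s\tilde\varepsilon\qquad\Longrightarrow\qquad A\tilde A'\prec_{2s}\varepsilon\tilde\varepsilon .
\end{equation}

If $A\prec_s\varepsilon$, we define stationary fields
\[
b_k(x)=\sum_yA^\flat(x,y)\pi_k(y-x),\qquad c_{kl}(x)=\sum_yA^\flat(x,y)\pi_k(y-x)\pi_l(y-x).
\]
The bound on the norm gives, w.o.p.,
\begin{equation}\label{e:bc}
|b_k|\lesssim\varepsilon\sqrt s,\qquad|c_{kl}|\lesssim\varepsilon s.
\end{equation}
By the symmetries, $\E[b_1]=\E[b_2]=\E[c_{12}]=\cR b_2=0$. The \emph{coefficients} of $A$ are
\begin{equation}
m(A)=\frac{\cR b_1}{\sqrt\nu\,s},\qquad v_k(A)=\frac{\E[c_{kk}]}{2s}\quad(k=1,2).
\end{equation}
By Lemma~\ref{l:relax}(a), their absolute values are $\lesssim\varepsilon$. By the same lemma, they depend on the choice of $A^\flat$ only through negligible errors, which we omit.

The first-order term in the product of $N$ successive kernels $H_s+A^{(j)}$ is
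\begin{equation}
\cS_NA=\sum_{j=0}^{N-1}H_{js}A^{(j)}H_{(N-1-j)s}.
\end{equation}
We have $\cS_N\cS_n=\cS_{Nn}$. Since $H_u\pi_k=\pi_k$, $H_u\pi_k^2=\pi_k^2+2u$ and $\E[b_k]=0$, the operator $\cS_NA$ has the same coefficients as $A$. Our goal is to show that nothing else survives when $N$ is large.

\subsection{Averages of local functions}

For a scale $s$, let $\cC_s(x)$ be the event that, during $[0,s]$, every strand that meets $B(x,w\sqrt s)$ has diameter at most $w\sqrt s$. It depends only on the clocks in $B(x,3w\sqrt s)$. On this event, the spins in $B(x,w\sqrt s)\times[0,s]$ are determined by these clocks and by the restriction of $\sigma_0$, or equally of $\sigma_s$, to $B(x,3w\sqrt s)$.

A strand has diameter larger than $a\sqrt{\nu s}$ with probability at most $Ce^{-ca}$. By \eqref{e:standing}, $w/\sqrt\nu\ge\gamma^{-7/2}$, and the ball contains at most $\exp(2\gamma^{-3})$ sites. Summing over the starting points of the strands,
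\begin{equation}\label{e:confine}
\P(\cC_s(x)^c)\le\exp(-\gamma^{-3}).
\end{equation}

\begin{lemma}\label{l:BG}
Let $s$ be a scale and $f$ a function of the spins at sites $\|x\|_\infty\le L^C\sqrt{\nu s}$ during $[0,s]$, with $|f|\le1$ and $\E[f]=0$. Let $f_{x,j}$ be its shift by $(x,js)$. Let $\psi_0,\dots,\psi_{n-1}$ satisfy $\sum_x|\psi_j(x)|\le1$ and $|\psi_j|\le1/(\sqrt D\,ns)$. Then, with $q=L^3$,
\[
\Big\|\sum_{j<n}\sum_x\psi_j(x)f_{x,j}\Big\|_q\lesssim\sqrt n\,\Big(\min(1,wn^{-1/4})+\frac{|\cR f|}{\sqrt{\nu s}}\Big)\lesssim\sqrt n .
\]
\end{lemma}

\begin{proof}
Let $F_j=\sum_x\psi_j(x)f_{x,j}$ and $a=|\cR f|/\sqrt{\nu s}\lesssim1$. By \eqref{e:confine}, replacing $f$ with $f\mathbf 1_{\cC_s(0)}$ has a negligible effect in $L^q$. Group the sites in squares of side $7w\sqrt s$. Each square has weight at most $Cw^2/n$, and the squares split into four families with independent contributions. Hoeffding's inequality gives $\|F_j\|_q\lesssim\min(1,w/\sqrt n)$.

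Let $\E_{(i)}$ be the conditional expectation given $(\sigma_u)_{u\le is}$. By Lemma~\ref{l:relax}(b),
\[
\|\E_{(j-J)}F_j\|_q\lesssim J^{-1}+aJ^{-1/2}.
\]
Fix $1\le J_0\le n$. Let $J$ run over $J_0,2J_0,4J_0,\dots$, and let $J_1$ be the first of these values that is at least $n$. Write
\[
F_j=\big(F_j-\E_{(j-J_0)}F_j\big)+\sum_{J<J_1}\big(\E_{(j-J)}F_j-\E_{(j-2J)}F_j\big)+\E_{(j-J_1)}F_j .
\]
The first term is a martingale difference sequence along each residue class of $j$ modulo $J_0+1$. So is the term of index $J$ along each class modulo $J$. Burkholder's inequality $\|\sum\zeta_i\|_q\le Cq(\sum\|\zeta_i\|_q^2)^{1/2}$ yields
\[
\Big\|\sum_{j<n}F_j\Big\|_q\lesssim\sqrt{nJ_0}\,\min(1,w/\sqrt n)+\sum_{J\le J_1}\sqrt{nJ}\,(J^{-1}+aJ^{-1/2}).
\]
As everywhere in this section, $ns\le M^4T$, so the sum has at most $CL$ terms. The choices $J_0=1$ and $J_0=\lceil\sqrt n\rceil$ give the two bounds in the minimum.
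\end{proof}

\subsection{Contraction}

\begin{proposition}\label{p:linear}
Let $s$ and $t=Ns$ be scales and let $A\prec_s\varepsilon$. Then
\begin{align}
\cS_NA&\prec_t\varepsilon,\label{e:bounded}\\
\cS_NA&\prec_t\varepsilon wN^{-1/4}+|m(A)|+|v_1(A)|+|v_2(A)|.\label{e:contract}
\end{align}
The constants depend only on those in the hypothesis. If the exceptional event in the hypothesis has probability $\delta$, the one in the conclusion has probability at most $\gamma^{-C}(\delta+e^{-L^3})$.
\end{proposition}

Note that $wN^{-1/4}\le\gamma^{20}$ when $N\ge M$.

\begin{proof}
We may assume that $A$ is local and $N\ge2$. Conditioning the heat kernels to jump by at most $L^4\sqrt t$ gives a local approximation of $\cS_NA$, so only the norm has to be estimated. We work on the event that $\|A^{(j)}\|_s\lesssim\varepsilon$ on a large ball for all $j<N$. We replace $b_k$ and $c_{kl}$ by $0$ where they violate \eqref{e:bc}. This has no effect on our event, respects the symmetries, and changes the coefficients negligibly. Set
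\[
\eta_n=\varepsilon\min(1,wn^{-1/4})+|m(A)|+|v_1(A)|+|v_2(A)|.
\]
Both assertions follow from $\|\cS_NA\|_t\lesssim\eta_N$.

\emph{Step 1: a block that is smoothed on both sides.} Let $n\le N$ be a power of $2$, $r=\sqrt{ns}$, and $K_n=H_{r^2}(\cS_nA)H_{r^2}$. We claim that w.o.p., on a large ball and for all $f$,
\begin{equation}\label{e:block}
|K_nf|+r|\nabla K_nf|\lesssim r\eta_n\|\nabla H_{r^2/2}f\|_\infty .
\end{equation}
Let $G=H_{r^2/2}f$ and assume $\|\nabla G\|_\infty\le1$. Then $K_nf=H_{r^2/2}\Phi$, where
\[
\Phi=\sum_{j<n}H_{u_j}A^{(j)}G_j,\qquad G_j=H_{u_j'}G,\qquad u_j,u_j'\in[r^2/2,\,3r^2/2].
\]
We have $\|\nabla^3G_j\|_\infty\le Cr^{-2}$. On a ball of radius $L^C\sqrt s$, the remainder of the second-order Taylor expansion of $G_j$ thus has seminorm $\lesssim s^{5/4}r^{-2}$. Consequently
\[
A^{(j)}G_j=\sum_kb^{(j)}_k\partial_kG_j+\frac12\sum_{k,l}c^{(j)}_{kl}\partial_k\partial_lG_j+O(L^C\varepsilon s^{3/2}r^{-2}).
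\]
The remainders contribute $\lesssim\varepsilon r/\sqrt n$ to $\Phi$, and the expectations of the $c_{kl}$ contribute at most $Cr(|v_1|+|v_2|)$. The contribution of $b_k$ to $|\Phi(x)|$ is at most
\begin{equation}\label{e:driftsum}
\sum_z\Big|\sum_{j<n}\sum_yH_{u_j}(x,y)H_{u_j'}(y,z)\,b^{(j)}_k(y)\Big|,
\end{equation}
which does not depend on $f$. By \eqref{e:heat}, the weights satisfy the assumptions of Lemma~\ref{l:BG} after division by $CD^{-1/2}r^{-2}e^{-|x-z|/(4r)}$, and these factors have a bounded sum over $z$. The $L^q$ norm of \eqref{e:driftsum} is therefore
\[
\lesssim\varepsilon r\min(1,wn^{-1/4})+\sqrt n\,|\cR b_k|/\sqrt{\nu s}\ \lesssim\ r\eta_n .
\]
For $c_{kl}-\E[c_{kl}]$ we argue in the same way with the kernel $\partial_kH_{u'_j}$, which brings a factor $1/r$. The resulting bound is $\lesssim\varepsilon s\sqrt n/r=\varepsilon r/\sqrt n$.

Thus $|\Phi|\le Y$ on a large ball, where $Y$ is a field that does not depend on $f$ and satisfies $\|Y(x)\|_q\lesssim r\eta_n$. Up to a negligible error, the supremum over $B(0,r)$ of the left side of \eqref{e:block} is at most $CD^{-1/2}r^{-2}\sum_xe^{-|x|/r}Y(x)$. By Markov's inequality, this exceeds $e$ times its $L^q$ norm with probability at most $e^{-L^3}$. A union bound proves the claim.

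\emph{Step 2: summing the blocks.} Let $[f]\le1$. In $\cS_NAf$, the term $j=N-1$ has norm $\lesssim\varepsilon N^{-1/4}$, by \eqref{e:smooth} and the bound $|A^{(N-1)}f|\lesssim\varepsilon s^{1/4}$. So does the term $j=0$, because $H_{t-s}f$ has seminorm $\lesssim N^{-1/4}$ on balls of radius $L^C\sqrt s$.

The other indices split into the blocks $\{n\le j<2n\}$ and $\{n\le N-1-j<2n\}$, for $n=1,2,4,\dots,N/4$. Up to a time shift, they contribute $K_nH_u$ and $H_uK_n$ respectively, where $u=(N-3n)s\ge t/4$. For the former, \eqref{e:block} and \eqref{e:smooth} give a supremum $\lesssim r\eta_nt^{-1/4}$ and a gradient $\lesssim\eta_nt^{-1/4}$, hence a seminorm $\lesssim\eta_nr^{1/2}t^{-1/4}$. For the latter they give $|K_nf|\lesssim\eta_nr^{1/2}$, and we apply \eqref{e:smooth} again. Each block thus has norm $\lesssim\eta_n(n/N)^{1/4}\le\eta_N$, and there are at most $CL$ blocks.
\end{proof}

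\section{Renormalization}\label{s:renorm}

\subsection{Good points}

Given $T$, we now use the notation of Section~\ref{s:linear} with $D=D_T$ and $\gamma=\gamma_T$. Let $P^\circ(x,\cdot)$ be the quenched law at time $T$ of the walk started from $x$ and stopped when it leaves $B(x,L^6\sqrt T)$.

\begin{definition}\label{d:good}
A point $x$ is \emph{good} for the slab $[0,T]$ if the following two conditions hold, and \emph{bad} otherwise.
\begin{enumerate}
\item[(G1)] For all $y\in B(x,L^6\sqrt T)$ and $u\in[0,T]$, the walk started from $y$ at time $u$ leaves $B(y,L^2\sqrt T)$ before time $T$ with quenched probability at most $1/2$.
\item[(G2)] $\|P^\circ-H_T\|_T(x)\le\gamma^{9/10}$.
\end{enumerate}
The definition is extended to other slabs by a shift. We say that $\cH(T)$ holds if \eqref{e:standing} is satisfied and
\[
\P\big(\text{all the points of }B(0,\sqrt T)\text{ are good}\big)\ge1-e^{-L^2}.
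\]
\end{definition}

Goodness depends only on the spins in $B(x,3L^6\sqrt T)$. By iterating (G1), the walk started from a good point is stopped with negligible probability. \emph{We assume $\cH(T)$ until the end of Section~\ref{ss:flow}.} The first lemma bounds the displacement from all points, good or bad.

\begin{lemma}\label{l:tails}
For $k\ge1$, the following holds with probability at least $1-Ce^{-ck}$. From any $x\in B(0,\sqrt T)$ and any time in $[0,T]$, the walk moves farther than $kw\sqrt T$ before time $T$ with quenched probability at most $Ce^{-ck}$.
\end{lemma}

\begin{proof}
Tile the plane with squares of side $w\sqrt T$. Call a tile nice if its points are good and $\cC_T$ holds at its center. These events have a bounded range of dependence, and they fail with probability at most $Cw^2e^{-L^2}$. By counting paths, with probability at least $1-Ce^{-ck}$, every self-avoiding path of $\lfloor k\rfloor$ tiles that starts in a tile meeting $B(0,\sqrt T)$ has at least half of its tiles nice. A walk that travels distance $kw\sqrt T$ visits such a path. Whenever it is in a nice tile, it has probability at least $1/2$ of staying within distance $L^2\sqrt T$ until time $T$. A failed attempt to do so visits at most four tiles. The strong Markov property concludes the proof.
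\end{proof}

Set $\rho=\gamma^{-6}\sqrt T$. For grid times $u\le u'$, let $\hat P_{u,u'}$ be the product, over the slabs of $[u,u']$, of the quenched kernels of the walk stopped at distance $\rho$ from its position at the start of the slab. Its range is less than $\Lambda$. By Lemma~\ref{l:tails} with $k=1/\gamma$, w.o.p.\ the probability of moving by $\rho$ within a slab is negligible, uniformly over the starting points in a large ball and the starting times. In particular $\hat P_{u,u'}$ differs negligibly from the true kernel in total variation. A union bound over slabs and starting points also gives, for $j\ge1$ and under the annealed law,
\begin{equation}\label{e:far}
\mathbb P\big(X\text{ leaves }B(0,j\Lambda)\text{ before time }M^4T\big)\le\gamma^{-C}j^2e^{-cj/\gamma}.
\end{equation}

\subsection{The corrected chain}

Let $H^\circ(x,\cdot)$ be $H_T(x,\cdot)$ conditioned on $B(x,L^6\sqrt T)$. Define
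\[
\chi(x)=\min\big(1,\ T^{-1/2}\operatorname{dist}(x,\text{bad points})\big),\qquad\tilde P(x,\cdot)=\chi(x)P^\circ(x,\cdot)+(1-\chi(x))H^\circ(x,\cdot),
\]
where the distance is taken for $|\cdot|$. Let $\tilde P_{u,u'}$ be the product of these kernels over the slabs of $[u,u']$, and set $\Delta_t=\tilde P_{0,t}-H_t$. Since $\chi$ vanishes at bad points and is $T^{-1/2}$-Lipschitz, we have $\|\Delta_T\|_T\le C\gamma^{9/10}$ everywhere. So $\Delta_T\prec_T\gamma^{9/10}$, with no exceptional event. Moreover $\Delta_{2u}=\cS_2\Delta_u+\Delta_u\Delta_u'$. Hence, for scales $s\le t$,
\begin{equation}\label{e:duhamel}
\Delta_t=\cS_{t/s}\Delta_s+\sum_{\text{scales }u\in[s,t)}\cS_{t/2u}(\Delta_u\Delta_u').
\end{equation}

\begin{lemma}\label{l:corrected}
For every scale $t$, we have $\Delta_t\prec_t\gamma^{9/10}$ and
\begin{equation}\label{e:firstorder}
\Delta_t-\cS_{t/T}\Delta_T\prec_t\gamma^{9/5}.
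\end{equation}
Moreover, w.o.p., for all grid times $u\le u'$ and all $f$ with $[f]\le1$, on a large ball,
\begin{equation}\label{e:alltimes}
[\tilde P_{u,u'}f]\le2,\qquad|\tilde P_{u,u'}f-H_{u'-u}f|\le C\gamma^{4/5}(u'-u)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta_t$ be the maximum, over the scales $s\le t$, of the probability that $\|\Delta_s\|_s>\gamma^{4/5}$ somewhere in $B(0,\sqrt s)$. Then $\delta_T=0$. Assume that $\delta_t\le e^{-L^3/2}$.

Outside an event of probability $\gamma^{-C}\delta_t$, the bound $\gamma^{4/5}$ holds on a large ball for all scales $s\le t$ and all time shifts. Any grid interval of length at most $t$ is a union of dyadic intervals, with at most two of each length. Each of them multiplies the seminorm by at most $1+C\gamma^{4/5}$. This and a telescopic sum give \eqref{e:alltimes} for $u'-u\le t$.

Take $f=d(x,\cdot)$ in \eqref{e:alltimes}. From any point of a large ball and any grid time, the chain is displaced at time $t$ by more than $C\sqrt t$ with probability at most $1/10$. By the Markov property at the exit time, it leaves the ball of radius $2C\sqrt t$ before time $t$ with probability at most $1/9$. Its jumps are at most $2L^6\sqrt T$. By iteration, it leaves the ball of radius $L^{10}\sqrt t$ with probability at most $e^{-L^3}$. Stopping it there provides a local approximation of $\Delta_t$.

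Thus $\Delta_s\prec_s\gamma^{4/5}$ for all scales $s\le t$, with constants that do not depend on $s$ or $t$. By \eqref{e:duhamel}, \eqref{e:product} and \eqref{e:bounded},
\[
\|\Delta_{2t}\|_{2t}\le L^C(\gamma^{9/10}+\gamma^{8/5})\le\gamma^{4/5}
\]
outside an event of probability $\gamma^{-C}(\delta_t+e^{-L^3})$, again with $C$ independent of $t$. As there are at most $CL$ scales, $\delta_t\le e^{CL^2-L^3}$ throughout, which closes the induction. The last display gives $\Delta_t\prec_t\gamma^{9/10}$. Inserting this in \eqref{e:duhamel} gives \eqref{e:firstorder}.
\end{proof}

\begin{lemma}\label{l:coeff}
For every scale $t$, up to errors $O(\gamma^{30})$,
\begin{equation}\label{e:coeff}
m(\Delta_t)=\frac{\mu_t}{\sqrt{\nu D}},\qquad v_1(\Delta_t)=\frac{D_t}D-1,\qquad v_2(\Delta_t)=0.
\end{equation}
If $t$ is a scale, or any real number in $[MT,M^4T]$, then
\begin{equation}\label{e:slow}
\Big|\frac{D_t}D-1\Big|+\frac{|\mu_t-\mu_T|}{\sqrt{\nu D}}\lesssim\gamma^{9/5}.
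\end{equation}
Finally, $\Delta_t\prec_t\gamma$ for all scales $t\ge MT$.
\end{lemma}

\begin{proof}
Let $f_j$ be the quenched mean of $\pi_1(X_t)$ for the walk stopped outside $B(0,j\Lambda)$. By \eqref{e:far} and Lemma~\ref{l:relax}(a), $t^{-1}\sum_{j\ge1}|\cR(f_{j+1}-f_j)|$ is negligible. With probability at least $1-\gamma^{-C}e^{-L^2}$, no slab has a bad point in $B(0,10\Lambda)$. In that case the walk and the corrected chain can be coupled so that they agree at grid times, except with negligible probability. Hence
\[
\|f_1-\Delta^\flat_t\pi_1(0)\|_2\le\gamma^{-C}e^{-L^2/2}\sqrt t,
\]
and Lemma~\ref{l:relax}(a) gives the first identity in \eqref{e:coeff}. The same comparison applies to second moments. It gives the other two identities, since $X^2$ is a simple random walk.

For scales, \eqref{e:slow} follows from \eqref{e:coeff} and \eqref{e:firstorder}, because $\cS_N$ preserves the coefficients. For a grid time $t$, cut $[0,t]$ into at most $CL$ dyadic intervals and expand the product of the corresponding kernels $H+\Delta$. The coefficients of the sum of the terms with one factor $\Delta$ are convex combinations of those just estimated. The sum of the terms with several such factors is $\prec_t\gamma^{9/5}$. The proof of \eqref{e:coeff} applies to grid times, so \eqref{e:slow} follows. For real $t\ge MT$, the last incomplete slab moves the walk by at most $\rho$, w.o.p. By Lemma~\ref{l:relax}(a), this changes the left side of \eqref{e:slow} by $\lesssim\rho/\sqrt t\le\gamma^{44}$.

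The last assertion follows from \eqref{e:firstorder} and \eqref{e:contract}, since the coefficients of $\Delta_T$ are $(\gamma,0,0)+O(\gamma^{30})$.
\end{proof}

\subsection{Renormalization argument}

We now remove the correction. Call a slab bad if it has a bad point in $B(0,10\Lambda)$. A union bound on bad slabs would lose a factor $\gamma^{-C}$ at each step, so we have to tolerate a few of them.

\begin{lemma}\label{l:heal}
With probability at least $1-e^{-4L^2/3}$, the bounds \eqref{e:alltimes} hold, all the bad slabs lie in one time interval of length $2\gamma^{-11}T$, and
\begin{equation}\label{e:heal}
|\hat P_{u,u'}f-\tilde P_{u,u'}f|\le\gamma^{-15}T^{1/4}[f]\quad\text{on }B(0,2\Lambda)
\end{equation}
for all grid times $u\le u'$ and all $f$.
\end{lemma}

\begin{proof}
Take two slabs at distance at least $\gamma^{-11}T$, and a ball of radius $\sqrt T$ for each. Let $E_i$, $i=1,2$, be the event that the $i$-th ball contains a bad point and that the corresponding shift of $\cC_T$ holds. Its conditional probability given the configuration at either end of its slab depends on at most $Cw^2\sqrt D\,T\lesssim\gamma^{-10}\nu T$ spins. The two events are independent given the configuration halfway between the slabs. By Cauchy--Schwarz, Lemma~\ref{l:relax}(c) and time reversal, $\P(E_1\cap E_2)\le e^{-3L^2/2}$. Together with \eqref{e:confine}, a union bound over $\gamma^{-C}$ choices proves the statement on bad slabs.

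Next, write
\[
\hat P_{u,u'}-\tilde P_{u,u'}=\sum_{[a,b]}\hat P_{u,a}(\hat P_{a,b}-\tilde P_{a,b})\tilde P_{b,u'},
\]
where the sum is over the slabs of $[u,u']$. We have $[\tilde P_{b,u'}f]\le2[f]$. A bad slab thus contributes at most $C\rho^{1/2}[f]=C\gamma^{-3}T^{1/4}[f]$. In the other slabs, the two kernels differ negligibly in total variation.
\end{proof}

\begin{proposition}\label{p:step}
If $\cH(T)$ holds and \eqref{e:standing} is satisfied at time $MT$, then $\cH(MT)$ holds.
\end{proposition}

\begin{proof}
Let $t=MT$, and mark with $+$ the objects attached to this time. By \eqref{e:slow}, $D_+/D$ and $\gamma_+/\gamma$ are $1+O(\gamma^{3/4})$. In particular $d\le2d_+$, the number $\ell_+^{1/2}$ is comparable to $\gamma t^{1/4}$, and $2e^{-4L^2/3}\le e^{-L_+^2}$. We work on the event of Lemma~\ref{l:heal}, intersected with the one described after Lemma~\ref{l:tails}. It suffices to show that all the points of $B(0,2\sqrt t)$ are then good at time $t$.

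By \eqref{e:alltimes} and \eqref{e:heal}, $\hat P_{u,t}d(x,\cdot)(x)\le Ct^{1/4}$ for $x\in B(0,2\Lambda)$ and grid times $u\le t$. As in Lemma~\ref{l:corrected}, and since the walk moves by at most $\rho\le\sqrt t$ within a slab, it leaves a ball of radius $C\sqrt t$ before time $t$ with probability at most $1/2$. This proves (G1). It also shows that $P^\circ_+$ and $\hat P_{0,t}$ differ negligibly, so we may prove (G2) for $\hat P_{0,t}$. By \eqref{e:changeD} and \eqref{e:slow}, we may compare it with $H_t$ instead of $H_t^{D_+}$.

Let $[f]_+\le1$. Set $f_1(x)=\inf_y(f(y)+2|x-y|^{1/2})$ and write $f=f_1+\ell_+^{1/2}g$. Then $[f_1]\le2$ and $0\le g\le1$. By \eqref{e:heal},
\[
(\hat P_{0,t}-H_t)f_1=\Delta_tf_1+O(\gamma^{10}t^{1/4}).
\]
The first term contributes $\lesssim\gamma$ to the norm in (G2) w.o.p., by Lemma~\ref{l:coeff}. The second contributes $O(\gamma^9)$, because $d_+\ge\ell_+^{1/2}$ off the diagonal.

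It remains to show that $\hat P_{0,t}$ smooths the bounded function $g$. One of the intervals $[0,t/4]$ and $[t/2,3t/4]$ contains no bad slab; call it $[a,b]$. The function $g_1=\hat P_{b,t}g$ is bounded by $1$, so $[g_1]\le2\ell^{-1/2}\le C\gamma^{-26}t^{-1/4}$. Cut $[a,b]$ into $64$ equal intervals. By \eqref{e:smooth} and Lemma~\ref{l:corrected}, w.o.p.\ the corrected kernel of each of them maps any $F$ with $|F|\le1$ to a function of seminorm at most $Ct^{-1/4}+\gamma^{4/5}[F]$. Hence $g_2=\tilde P_{a,b}g_1$ satisfies $[g_2]\le Ct^{-1/4}$. As $[a,b]$ has no bad slab, \eqref{e:heal} gives
\[
\hat P_{0,t}g=\tilde P_{0,a}g_2+O(\gamma^{10}).
\]
With \eqref{e:alltimes}, we obtain $[\hat P_{0,t}g]_+\le Ct^{-1/4}$ on $B(0,4\sqrt t)$. The same bound holds for $H_tg$. So $\ell_+^{1/2}g$ contributes at most $C\gamma$ to the norm. The total is $\lesssim\gamma$, hence at most $\gamma_+^{9/10}$.
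\end{proof}

\subsection{Flow of the parameters}\label{ss:flow}

Recall the definition of $\beta_t$ in \eqref{e:beta}.

\begin{proposition}\label{p:flow}
Under $\cH(T)$, for every scale $t\in[M^2T,M^4T/2]$,
\begin{equation}\label{e:flow}
D_{2t}-D_t=2\nu\beta_t\mu_t^2+O(D_t\gamma_t^{5/2}),\qquad\mu_{2t}-\mu_t=-\beta_t\mu_t^3+O(\mu_t\gamma_t^{5/2}).
\end{equation}
\end{proposition}

\begin{proof}
Let $s=MT$, $\bar\gamma=\gamma_s$ and $\beta=\beta_s$. In this proof we keep the same corrected chain, but we take $D=D_s$ in the definitions of $H$ and of the coordinates. By \eqref{e:slow} and \eqref{e:changeD}, we still have $\Delta_T\prec_T\gamma^{9/10}$. So Lemma~\ref{l:corrected} and \eqref{e:coeff} remain valid.

\emph{Step 1: expansion of the kernel.} Let $\theta_1$ be the uniform law on $[-R,R]^2\cap\ZZ^2$, where $R=\lceil\sqrt{\nu T}\rceil$. Define
\[
\theta=\theta_1*\theta_1*\theta_1,\qquad\varphi_j=\theta*\sigma_{jT},\qquad W_Tf=\sqrt\nu\,T\varphi_0\,\partial_1H_Tf,\qquad W_u=\cS_{u/T}W_T .
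\]
The variable $\theta_1*\sigma_0(x)$ has $L^q$ norm at most $C\sqrt q/R$. The kernel $\theta_1*\theta_1$ is $O(R^{-2})$ and has increments $O(R^{-3})$. Hence $|\varphi_0|+\sqrt T|\nabla\varphi_0|\lesssim(\nu T)^{-1/2}$ on a large ball, w.o.p. To satisfy \eqref{e:crude}, we truncate $\varphi_j$ at $\pm L^2/\sqrt{\nu T}$. By Hoeffding's inequality and Lemma~\ref{l:relax}(a), this has a negligible effect on the coefficients computed below, so we ignore it there. We get $W_T\prec_T1$, with coefficients $(m,v_1,v_2)=(1,0,0)$. By \eqref{e:bounded}, the same holds for every $W_u$.

The coefficients of $\Delta_T-\bar\gamma W_T$ are $\lesssim\gamma^{9/5}$, by Lemma~\ref{l:coeff}. Thus \eqref{e:contract} and \eqref{e:firstorder} give
\begin{equation}\label{e:order1}
\Delta_u-\bar\gamma W_u\prec_u\gamma^{9/5}\qquad\text{for all scales }u\ge s .
\end{equation}
By our choice of $D$ and $\bar\gamma$, the coefficients of $\Delta_s-\bar\gamma W_s$ are $O(\gamma^{30})$. Since $t/s\ge M$, \eqref{e:contract} gives $\cS_{t/s}(\Delta_s-\bar\gamma W_s)\prec_t\gamma^{20}$. Set
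\[
V_t=\sum_{\text{scales }u\in[s,t)}\cS_{t/2u}(W_uW_u')\prec_t1 .
\]
Inserting \eqref{e:order1} in \eqref{e:duhamel}, we find $\Delta_t-\bar\gamma W_t-\bar\gamma^2V_t\prec_t\gamma^{14/5}$. Therefore
\begin{equation}\label{e:order3}
\Delta_t\Delta_t'-\bar\gamma^2W_tW_t'-\bar\gamma^3(V_tW_t'+W_tV_t')\prec_{2t}\gamma^{19/5}.
\end{equation}
Since $\Delta_{2t}=\cS_2\Delta_t+\Delta_t\Delta'_t$, the coefficients of $\Delta_t\Delta_t'$ are the increments of those in \eqref{e:coeff}. Also $m(W_tW_t')=0$, because this operator is even in $\sigma$. So
\begin{equation}\label{e:increments}
\begin{split}
(D_{2t}-D_t)/D&=\bar\gamma^2\,v_1(W_tW_t')+O(L^C\gamma^3),\\
(\mu_{2t}-\mu_t)/\sqrt{\nu D}&=\bar\gamma^3\,m(V_tW_t'+W_tV_t')+O(L^C\gamma^{19/5}).
\end{split}
\end{equation}

\emph{Step 2: the diffusivity.} Let $N=t/T\ge M^2$ and $\Gamma_k(z)=\E[\varphi_0(0)\varphi_k(z)]=\theta*\theta*p_{kT}(z)$. We use Fourier transforms on $[-\pi,\pi]^2$, and $\int$ is the integral against $\dd\xi/(2\pi)^2$. We have
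\[
\hat H_{kT}\hat\Gamma_k=\hat\theta^2\exp\big(-2kT[(D+\nu)(1-\cos\xi_1)+(1+\nu)(1-\cos\xi_2)]\big),
\]
with $\hat\theta^2=1+O(\nu T\|\xi\|^2)$ and $\partial_{\xi_1}\hat\theta^2=O(\nu T\|\xi\|)$. Comparison with the Gaussian integral gives
\begin{equation}\label{e:Ik}
I_k:=\int\sin^2\xi_1\,\hat H_{kT}\hat\Gamma_k=\frac{\beta}{(kT)^2\log2}+O\Big(\frac1{\nu^2T^2k^3}\Big).
\end{equation}
Note that $\nu^2\beta\le C$, and that
\begin{equation}\label{e:harmonic}
\sum_{0\le i<N\le j<2N}\frac1{j-i}=2N\log2+O(1),\qquad\sum_{0\le i<N\le j<2N}\frac1{(j-i)^2}=O(\log N).
\end{equation}
The operator $W_tW_t'$ is a sum over pairs of slabs $i<N\le j$. With $k=j-i$, such a pair contributes to $\E[W_tW_t'\pi_1^2(0)]$ the amount
\[
2\nu T^2\,\partial_1H_{kT}(\pi_1\Gamma_k)(0)=-2\nu T^2\int\sin\xi_1\,\hat H_{kT}\,\partial_{\xi_1}\hat\Gamma_k=4\nu^2kT^3I_k+O(T/k^2).
\]
We sum with \eqref{e:harmonic} and divide by $4NT$ to obtain
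\begin{equation}\label{e:loopD}
v_1(W_tW_t')=2\nu^2\beta+O(\gamma^{30}).
\end{equation}

\emph{Step 3: the mobility.} The operator $V_tW_t'+W_tV_t'$ is a sum over triples of slabs $i<j<k$ with $i<N\le k$. The triples that appear are those with no two indices in the same dyadic block of $M$ slabs. For given $i$ and $k$, there are $k-i+O(M)$ admissible values of $j$. Let $a=j-i$ and $b=k-j$. A triple contributes to the response of $(V_tW_t'+W_tV_t')\pi_1(0)$ the amount
\begin{equation}\label{e:triple}
\nu^{3/2}T^3\sum_{y,z}\partial_1H_{aT}(0,y)\,\partial_1H_{bT}(y,z)\,\cR\big(\varphi_i(0)\varphi_j(y)\varphi_k(z)\big).
\end{equation}
Given $\omega$, a product of three spins has mean $h^3$ if they lie on distinct strands, and mean $h$ otherwise. By inclusion-exclusion,
\[
\cR\big(\varphi_i(0)\varphi_j(y)\varphi_k(z)\big)=\Gamma_a(y)+\Gamma_b(z-y)+\Gamma_{a+b}(z)-2\Gamma^*,
\]
where $\Gamma^*$ accounts for three spins on one strand. By \eqref{e:p}, $0\le\Gamma^*\le C/(\nu^2T^2ab)$.

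The first two terms do not contribute to \eqref{e:triple}, because $\partial_1H$ annihilates constants. The third contributes $\nu^{3/2}T^3\partial_1^2H_{(a+b)T}\Gamma_{a+b}(0)=-\nu^{3/2}DT^3I_{k-i}$. The fourth contributes $O(\nu^{-1/2}(ab)^{-3/2})$ by \eqref{e:heat}. At most $a+b$ triples share the same $(a,b)$, so these last terms add up to $O(\sqrt{N/\nu})$. We sum with \eqref{e:Ik} and \eqref{e:harmonic}, and divide by $2\sqrt\nu NT$. As $D\le2\nu L^2$, we find
\begin{equation}\label{e:loopmu}
m(V_tW_t'+W_tV_t')=-\nu D\beta+O\Big(\frac{L^2M\log N}N+\frac1{\sqrt N}\Big)=-\nu D\beta+O(\gamma^{30}).
\end{equation}

Insert \eqref{e:loopD} and \eqref{e:loopmu} in \eqref{e:increments}, and recall that $\mu_s^2=\nu D\bar\gamma^2$. This gives \eqref{e:flow} with the main terms evaluated at time $s$. Divided by $D$ and $\mu_s$ respectively, these terms are $\lesssim\gamma^2$. By \eqref{e:slow}, evaluating them at time $t$ multiplies them by $1+O(\gamma^{3/4})$, which the error terms absorb.
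\end{proof}

\subsection{Triggering}

\begin{lemma}\label{l:trigger}
If $\kappa=\lambda/\sqrt\nu$ is small enough, then $D_1=1+O(\kappa)$, $\mu_1=2\lambda(1+O(\kappa))$, and $\cH(1)$ holds.
\end{lemma}

\begin{proof}
Condition on the jump times $u_1<\dots<u_n$ of $X$ in $[0,1]$, which form a Poisson process of rate $4$. The quenched probability of a given path is $4^{-n}\prod_j(1+\lambda\epsilon_j\sigma_{u_j}(z_j))$. Here $z_j$ is the origin of the $j$-th step and $\epsilon_j\in\{-1,0,1\}$ is the first coordinate of that step.

If the points $(z_j,u_j)$ lie on distinct strands, the conditional mean of the product given $\omega$ is $\prod_j(1+\lambda\epsilon_jh)$, as for a homogeneous walk with drift $2\lambda h$. Otherwise the difference between the two, and its derivative in $h$, are at most $C^n\lambda^2$. By \eqref{e:p}, the second case has probability at most $C\sum_{i<j}(1+\nu(u_j-u_i))^{-1}$. Averaging over the jump times,
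\[
|D_1-1|+|\mu_1-2\lambda|\le C\lambda^2\log(2+\nu)/\nu\le C\lambda\kappa .
\]
So $\gamma_1=2\kappa(1+O(\kappa))$, and \eqref{e:standing} holds because $\nu\le\kappa^{-2}$. Condition (G1) is always satisfied at $T=1$.

For (G2), let $Y_u(x)=\int_0^u\sigma_r(x)\,\dd r$. The expected number of strands that visit $x$ during $[0,1]$ is at most $1+4\nu$. By \eqref{e:p} and the Markov property, the time that one of them spends at $x$ has an exponential tail on the scale $C\log(2+\nu)/\nu$. W.o.p., all these times are therefore $\lesssim1/\nu$. Given $\omega$, $Y_u(x)$ is a sum of independent signs weighted by occupation times whose sum is at most $1$. Hoeffding's inequality, applied on a mesh of size $1/(1+\nu)$ in $u$, gives $\sup_{u\le1}|Y_u|\lesssim\nu^{-1/2}$ on a large ball, w.o.p.

Let $P_{u,1}$ be the quenched kernel from time $u$ to time $1$. With $D=1$, Duhamel's formula reads
\[
P_{0,1}-H_1=2\lambda\int_0^1H_u\,\sigma_u\,\partial_1P_{u,1}\,\dd u .
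\]
The kernels $H_u$ and $\partial_1P_{u,1}$ and their derivatives in $u$ are $O(e^{-|x-y|})$. An integration by parts in $u$ shows that $\|P_{0,1}-H_1\|_1\lesssim\kappa$, w.o.p. Stopping the walk has a negligible effect, and (G2) follows with \eqref{e:changeD}.
\end{proof}

\subsection{Induction}\label{ss:induction}

Let $T_0=1$ and $T_{k+1}=M_kT_k$, where $M_k$ is the value of $M$ at time $T_k$. We show that $\cH(T_k)$ holds for all $k$ if $\kappa$ is small. Write $L_t=\log(1/\gamma_t)$, and let $t$ run over the powers of $2$.

Assume $\cH(T_0),\dots,\cH(T_k)$. By \eqref{e:slow}, $D_t$ and $\mu_t/(2\lambda)$ are $1+O(\kappa^{3/4})$ for $t\le M_0^2$. Also by \eqref{e:slow}, $M_{j+1}\le4M_j$. So the intervals $[M_j^2T_j,M_j^4T_j/2]$, $j\le k$, cover $[M_0^2,M_k^4T_k/2]$. In this range \eqref{e:flow} holds and $D_t\le2\nu L_t^2$. Using $\mu_t^2=\nu D_t\gamma_t^2$ and $\nu^2\beta_t\ge cL_t^{-3}$, we deduce that $D_{2t}\ge D_t$ and
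\begin{align}
\gamma_{2t}^{-2}-\gamma_t^{-2}&=2\nu\beta_t(\nu+D_t)+O(\gamma_t^{1/2})\in[c/L_t,\,C],\label{e:gammaflow}\\
(D_{2t}+2\nu\log\mu_{2t})-(D_t+2\nu\log\mu_t)&=O(\nu L_t^2\gamma_t^{5/2}).\label{e:conserved}
\end{align}
By \eqref{e:gammaflow}, $\gamma_t\le3\kappa$ and $\log t\le CL_t\gamma_t^{-2}$. Comparison with an integral also gives
\begin{equation}\label{e:summable}
\sum_tL_t^2\gamma_t^{5/2}\le\kappa^{1/3}.
\end{equation}
Since $\mu_t\ge c\gamma_t$, \eqref{e:conserved} then yields $\frac12\le D_t\le2+\nu+2\nu\log(2\lambda/\mu_t)\le C\nu L_t$. Finally $\nu\le\kappa^{-2}\le9\gamma_t^{-2}$. Thus \eqref{e:standing} holds at time $T_{k+1}$, and Proposition~\ref{p:step} gives $\cH(T_{k+1})$.

\subsection{Proof of Theorem \ref{t:main}}

\subsubsection{Diffusivity and mobility}

Now $\lambda$ and $\nu$ are fixed, and $t\to\infty$ along the powers of $2$. By \eqref{e:gammaflow}, $\gamma_t\to0$. By \eqref{e:conserved} and \eqref{e:summable}, there is a number $K_0$ such that
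\begin{equation}\label{e:Dmu}
D_t=\nu\log a_t+K_0+o(1),\qquad\text{where }a_t=\mu_t^{-2}.
\end{equation}
Since $\nu D_ta_t=\gamma_t^{-2}\to\infty$, both $a_t$ and $D_t$ diverge. The second equation in \eqref{e:flow} gives
\[
a_{2t}-a_t\sim2\beta_t\sim\frac{\log2}{4\pi\sqrt{1+\nu}\,(\nu\log a_t)^{3/2}} .
\]
Summing, $a_t(\nu\log a_t)^{3/2}\sim\log t/(4\pi\sqrt{1+\nu})$. In particular $\log a_t\sim\log\log t$, and part 3 follows. Inserting it in \eqref{e:Dmu} gives part 1. Both statements extend to real $t$ by \eqref{e:slow}, since $D_t\gamma_t\to0$.

\subsubsection{Invariance principle}

At time $T_k$ we have $k\le\log_2T_k\le2\gamma^{-3}$, so $L\ge\frac13\log(k/2)$. By the Borel--Cantelli lemma, the event of Lemma~\ref{l:heal} and the one described after Lemma~\ref{l:tails} almost surely hold at $T_k$ for all large $k$. Fix such an environment.

Let $t\in[T_{k+1},T_{k+2}]$, and use the notation attached to $T=T_k$. For fixed $U>0$ and large $k$, we have $Ut\le M^4T$. Outside an event of negligible quenched probability, the walk stays in $B(0,\Lambda)$ and moves by at most $\rho=o(\sqrt t)$ within each slab.

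If $F$ is bounded and Lipschitz on $\RR^2$, then $f=F(\pi(\cdot)/\sqrt{2t})$ satisfies $[f]\le C_Ft^{-1/4}$. By \eqref{e:alltimes} and \eqref{e:heal},
\[
|\hat P_{u,u'}f-H_{u'-u}f|\le C_{F,U}\,\gamma^{4/5}\quad\text{on }B(0,2\Lambda),\text{ for all grid times }u\le u'\le Ut .
\]
Thus the transition operators of $\pi(X_{\cdot\,t})/\sqrt{2t}$, applied to $F$, converge to those of standard Brownian motion, uniformly in the two times and in the starting point. The Markov property gives the convergence of the finite-dimensional distributions, and Aldous' criterion gives tightness. Since $D_{T_k}\sim D_t\sim\nu\log\log t$, this proves part 2.\qed

\section{Open problems}\label{s:open}

\paragraph{Strong disorder}
The smallness of $\lambda/\sqrt\nu$ serves only to start the induction. Does Theorem~\ref{t:main} hold for all $\lambda$ and $\nu$, or is there a phase in which $\gamma_t$ stays of order one?

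\paragraph{Walks without symmetry}
For general jump rates, zero speed has to be obtained by tuning the density. The mean drift is then a further coefficient, which grows under $\cS_N$. We expect the order $t\log\log t$ at the critical density, and likewise on the Poisson system of independent walks.

\paragraph{Dimension one}
On the line, density fluctuations on the diffusive scale have size $t^{-1/4}$, and a weak disorder grows with the scale. Our method says nothing about the long-time behavior there, and the conjectures of \cite{AT,Hu} at zero speed remain open.

\begin{thebibliography}{99}\small
\bibitem{ABBT} J. Allasia, R. Baldasso, O. Blondel, A. Teixeira. Random Markov property for random walks in random environments. arXiv:2409.12515.
\bibitem{ABK} S. Armstrong, A. Bou-Rabee, T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.
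\bibitem{AT} L. Avena, P. Thomann. Continuity and anomalous fluctuations in random walks in dynamic random environments: numerics, phase diagrams and conjectures. \emph{J. Stat. Phys.} 147 (2012).
\bibitem{BHKT} R. Baldasso, M. Hil\'ario, D. Kious, A. Teixeira. Fluctuation bounds for symmetric random walks on dynamic environments via Russo--Seymour--Welsh. Preprint (2023).
\bibitem{BV} S. A. Bethuelsen, F. V\"ollering. Random walks on random walks: non-perturbative results in high dimensions. arXiv:2411.13926.
\bibitem{BHT} O. Blondel, M. Hil\'ario, A. Teixeira. Random walks on dynamical random environments with nonuniform mixing. \emph{Ann. Probab.} 48 (2020).
\bibitem{BZ} E. Bolthausen, O. Zeitouni. Multiscale analysis of exit distributions for random walks in random environments. \emph{Probab. Theory Related Fields} 138 (2007).
\bibitem{BK} J. Bricmont, A. Kupiainen. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} 142 (1991).
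\bibitem{CHT} G. Cannizzaro, L. Haunschmid-Sibitz, F. Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2D GFF. \emph{Ann. Probab.} 50 (2022).
\bibitem{CZ} F. Comets, O. Zeitouni. A law of large numbers for random walks in random mixing environments. \emph{Ann. Probab.} 32 (2004).
\bibitem{CKR} G. Conchon-Kerjan, D. Kious, P.-F. Rodriguez. Sharp threshold for the ballisticity of the random walk on the exclusion process. arXiv:2409.02096.
\bibitem{CP} G. Conchon-Kerjan, T. Palaniappan. Law of large numbers for a random walk on dynamic environments with drift. arXiv:2605.26869.
\bibitem{DL} B. Derrida, J. M. Luck. Diffusion on a random lattice: weak-disorder expansion in arbitrary dimension. \emph{Phys. Rev. B} 28 (1983).
\bibitem{Fi} D. S. Fisher. Random walks in random environments. \emph{Phys. Rev. A} 30 (1984).
\bibitem{HKT} M. Hil\'ario, D. Kious, A. Teixeira. Random walk on the simple symmetric exclusion process. \emph{Comm. Math. Phys.} 379 (2020).
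\bibitem{Hu} F. Huveneers. Response to a small external force and fluctuations of a passive particle in a one-dimensional diffusive environment. \emph{Phys. Rev. E} 97 (2018).
\bibitem{HS} F. Huveneers, F. Simenhaus. Random walk driven by the simple exclusion process. \emph{Electron. J. Probab.} 20 (2015).
\bibitem{HS2} F. Huveneers, F. Simenhaus. Evolution of a passive particle in a one-dimensional diffusive environment. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{JLQY} E. Janvresse, C. Landim, J. Quastel, H.-T. Yau. Relaxation to equilibrium of conservative dynamics I: zero-range processes. \emph{Ann. Probab.} 27 (1999).
\bibitem{JM} M. Jara, O. Menezes. Symmetric exclusion as a random environment: invariance principle. \emph{Ann. Probab.} 48 (2020).
\bibitem{Li} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem{Mou} Q. Moulard. Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process. arXiv:2610.18847.
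\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{SZ} A.-S. Sznitman, O. Zeitouni. An invariance principle for isotropic diffusions in random environment. \emph{Invent. Math.} 164 (2006).
\bibitem{SZe} A.-S. Sznitman, M. Zerner. A law of large numbers for random walks in random environment. \emph{Ann. Probab.} 27 (1999).
\bibitem{TV} B. T\'oth, B. Valk\'o. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. \emph{J. Stat. Phys.} 147 (2012).
\bibitem{Yau} H.-T. Yau. $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process. \emph{Ann. of Math.} 159 (2004).
\end{thebibliography}

\end{document}
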